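# Two-sided homogeneous sets of triples have single-exponential Ramsey numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every red/blue colouring of the triples of a set of size $2^{n^C}$ contains disjoint $n$-sets $A,B$ such that all triples of type $AAB$ have one colour and all triples of type $ABB$ have one colour. The previous bound was double exponential, and a single exponential is necessary. This determines the tower height of the two-colour Ramsey problem for $K_n\square K_n$ and of the two-dimensional Erdős–Szekeres problem of Fishburn and Graham. We also show that stepping-up constructions cannot prove the remaining case $r_4(5,4;n)$ of the Erdős–Hajnal tower conjecture.

## 1. Introduction

Du, Hu, Liu and Wang [3] proved that $r_4(5,n)\ge 2^{2^{cn^{1/7}}}$, and the exponent was improved to $1/5$ in [8]. So the Erdős–Rado upper bound [6] has the correct tower height for every off-diagonal clique Ramsey number. Two central tower-height questions remain.

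- The diagonal number satisfies $2^{\Omega(n^2)}\le r_3(n,n)\le 2^{2^{O(n)}}$.
- Let $r_4(5,4;n)$ be the least $N$ such that every $N$-vertex 4-graph has five vertices spanning at least four edges, or an independent $n$-set. Erdős and Hajnal [4] conjectured that it is double exponential in a power of $n$. The best lower bound is $2^{n^{\Omega(\log\log n)}}$ [7].

The method of [3] cannot settle the second question. For distinct $u,v\in\{0,\dots,2^m-1\}$, let $\delta(u,v)$ be the highest binary digit in which they differ. A *stepping-up 4-graph* is one in which membership of $v_1<\dots<v_4$ depends only on $(\delta(v_1,v_2),\delta(v_2,v_3),\delta(v_3,v_4))$.

**Proposition 1.** A stepping-up 4-graph with no independent $n$-set, in which any five vertices span at most three edges, has at most $2^{n^{O(\log n)}}$ vertices.

This suggests attacking the upper bounds instead. The independent sets behind Proposition 1 are balanced binary trees, in which each half is homogeneous with respect to the other. The Erdős–Rado argument splits off one vertex at a time and gives homogeneity in one direction only. The first question is therefore whether two sets can be made homogeneous *with respect to each other* at the cost of one exponential. We show that, for two-colourings of triples, they can.

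A *grid colouring* of $X\times Y$ gives each row $x\in X$ a red/blue colouring $c_x$ of the pairs of $Y$, and each column $y\in Y$ a red/blue colouring $c_y$ of the pairs of $X$. A *homogeneous $n$-grid* is a pair of $n$-sets $A\subseteq X$, $B\subseteq Y$ such that:

- $c_x(y,y')$ is constant over $x\in A$ and distinct $y,y'\in B$;
- $c_y(x,x')$ is constant over $y\in B$ and distinct $x,x'\in A$.

Let $G(n)$ be the least $N$ such that $|X|=|Y|=N$ forces a homogeneous $n$-grid.

A random colouring gives $G(n)\ge 2^{\Omega(n^2)}$. Either condition alone costs a single exponential, by Ramsey's theorem and the pigeonhole principle. Imposing the two in turn gives $G(n)\le 2^{2^{O(n)}}$. Girão, Kronenberg and Scott [11] proved double-exponential bounds in every dimension. To my knowledge, nothing below double exponential was known for $G(n)$.

**Theorem 2.** There is an absolute constant $C$ such that $G(n)\le 2^{n^C}$ for all $n\ge2$. Thus $G(n)=2^{n^{\Theta(1)}}$.

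**Corollary 3.** Every red/blue colouring of the triples of an $N$-set contains disjoint sets $A,B$ of size $(\log N)^{\Omega(1)}$ such that the triples of type $AAB$ are monochromatic and the triples of type $ABB$ are monochromatic.

To deduce this, split the ground set into halves $X,Y$ and read the crossing triples as a grid colouring. The blow-up theorem of Mubayi [15] controls triples with vertices in three different parts. Here every triple has two vertices in one part.

Let $M_2(n)$ be the least $N$ such that every $N\times N$ array of distinct reals has an $n\times n$ subarray whose rows are all increasing or all decreasing, and likewise for its columns. Fishburn and Graham [10] introduced this function and proved $M_2(n)\ge 2^{\Omega(n\log n)}$. Bucić, Sudakov and Tran [1] proved $M_2(n)\le 2^{2^{(2+o(1))n}}$. Colouring pairs as increasing or decreasing gives the tower height.

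**Corollary 4.** $M_2(n)=2^{n^{\Theta(1)}}$.

We do not determine the tower height of $r_3(n,n)$ or $r_4(5,4;n)$, and we do not improve the exponent for $r_4(5,n)$. The two colours in Corollary 3 may differ.

**Outline.** We keep a finite set $A$ of rows and a random tuple $(x,y_1,\dots,y_n)$ which almost always extends $A$ to an all-blue grid. In each round we replace every $y_i$ by a block of $n$ points that is monochromatic in row $x$, and we choose another row $x'$ that behaves like $x$. If there is no homogeneous grid, then sufficiently often every block contains a column in which $xx'$ is blue. We keep one such column from each block and add $x$ to $A$. This dichotomy is in the spirit of the Halpern–Läuchli theorem [12].

The difficulty is the cost of the blow-up. Repeated use of Hölder's inequality multiplies the logarithm of the density by $n^n$. Lemmas 7 and 8 show that blowing up and then selecting a transversal costs only an additive amount. The counting in Section 3 adapts ideas of Kelley and Meka [14], developed for graphs in [9, 13]. We prove it in full because we need polynomial dependence on the number of vertices.

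## 2. Conventions

Logarithms are natural, and $|\alpha|$ denotes the total mass of a measure $\alpha$. It suffices to treat large $n$ that are powers of two. We choose
$$n\ll 1/\eta\ll K\ll L\ll r,$$
each parameter being a sufficiently large fixed power of the previous one, and put $\Delta=K/n^2$. Implied constants are absolute and do not depend on these powers. Since $n$ is large, $\log r\le n/10$.

A quantity is *moderate* if it is at most $\exp(L^{O(1)})$, and *negligible* if it is at most $\exp(-r+L^{O(1)})$. We write "negl" for negligible terms.

Throughout Sections 3–6 we fix a grid colouring with $|X|=|Y|\ge\exp(r^3)$ and **assume that it has no homogeneous $n$-grid**. Pairs $(y,y)$ and $(x,x)$ are coloured arbitrarily.

The proof starts from uniform measures and has at most $2n$ steps. Each step multiplies the largest atom of each underlying probability measure by at most $\exp(r^2)$. Hence all these atoms stay below $e^{-r}$.

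Ramsey's theorem, applied to $4^n$ independent samples, gives the following.

> **(R)** In any red/blue colouring of pairs, $n$ independent samples from a probability measure with negligible atoms are distinct and monochromatic with probability at least $4^{-n^2}/2$.

## 3. Counting

A kernel $w\ge0$ on a product of two probability spaces is *$\delta$-spread* if its values are moderate and
$$\mathbb E\,w(u,u')f(u)f'(u')\le(1+\delta)\,\mathbb Ef\,\mathbb Ef'+\mathrm{negl}$$
for all $[0,1]$-valued $f,f'$. By scaling, this also holds for moderate $f,f'\ge0$. In particular, spreadness persists if we pass to probability measures of moderate density.

**Deleting an edge.** Suppose $\Phi$ is a moderate product of nonnegative factors, none of which depends on both $u$ and $u'$. Fixing all other variables gives
$$\mathbb E[w(u,u')\Phi]\le(1+\delta)\mathbb E\Phi+\mathrm{negl}.$$

**Lemma 5.** Let $k\le n^2$, $p\le L^{O(1)}$ and $\delta\ge\eta$. For $l\le k$, let $g_l$ be a $\delta$-spread kernel on $U_l\times\Omega$ with mean at least $1-\delta$. Then there are sets $U_l'\subseteq U_l$ of measure at least $1-3\sqrt\delta$ such that
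$$\mathbb E_\omega\prod_l g_l(u_l,\omega)\ge1-O(k^2\sqrt\delta)$$
for all $(u_l)\in\prod U_l'$ outside a set of product measure at most $e^{-p}$.

*Proof.* Put $\varepsilon=\sqrt\delta$. We may assume that $k^2\varepsilon$ is small and that $p$ is even. Let $U_l'$ consist of the $u$ with $\mathbb E_\omega g_l(u,\omega)\ge1-\varepsilon$. If its complement has measure $\beta$, then
$$1-\delta\le\beta(1-\varepsilon)+(1+\delta)(1-\beta)+\mathrm{negl},$$
so $\beta\le3\varepsilon$.

Sample $u_l\in U_l'$ independently. Put $F_j=\prod_{l\le j}g_l(u_l,\cdot)$ and $p_j=p+2(k-j)$. Let $F$ be any of the random functions $F_j$ or $g_l(u_l,\cdot)$, and let $F'$ be an independent copy. Inner products are over $\Omega$, and norms are over the random samples.

Expanding and deleting edges gives $\mathbb E\langle F,F'\rangle^P\le2(1+\delta)^{2kP}$ for any $P\le L^{O(1)}$. So $\langle F,F'\rangle\le(1+\delta)^{2k}(1+\varepsilon)$ except with probability at most $2(1+\varepsilon)^{-P}$. This inner product is always moderate, so taking $P$ large gives
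$$\|(\langle F,F'\rangle-1)_+\|_{p_0}=O(\varepsilon).$$
In the same way, $\|(\langle F,1\rangle-1)_+\|_{p_0}=O(\varepsilon)$.

The variable $V=\langle F-1,F'-1\rangle$ has moments $\mathbb EV^q=\|\mathbb E(F-1)^{\otimes q}\|_{L^2(\Omega^q)}^2\ge0$. For odd $q$ this implies $\|V\|_q\le2\|V_+\|_q$. Taking $q=p_j-1$, we get
$$\|V\|_{p_{j+1}}\le O(\varepsilon)+4\|\langle F,1\rangle-1\|_{p_j}.\tag{1}$$

Put $\varepsilon_j=\|\langle F_j,1\rangle-1\|_{p_j}$ and $g=g_{j+1}(u_{j+1},\cdot)$. By the choice of $U'_{j+1}$ and the upper-tail bound, $\|\langle g,1\rangle-1\|_{p_0}=O(\varepsilon)$. We have
$$\langle F_{j+1},1\rangle-1=(\langle F_j,1\rangle-1)+(\langle g,1\rangle-1)+\langle F_j-1,g-1\rangle.$$
For independent random functions $a,b$ and even $q$, Cauchy–Schwarz applied to $\mathbb Ea^{\otimes q}$ and $\mathbb Eb^{\otimes q}$ gives
$$\|\langle a,b\rangle\|_q^2\le\|\langle a,a'\rangle\|_q\,\|\langle b,b'\rangle\|_q.$$
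Together with (1), this yields $\varepsilon_{j+1}\le\varepsilon_j+O\big(\sqrt{\varepsilon(\varepsilon+\varepsilon_j)}\big)$. Since $\varepsilon_0=0$, we obtain $\varepsilon_k=O(k^2\varepsilon)$. Markov's inequality finishes the proof. ∎

**Lemma 6.** Let $b,t\le n$ and $\delta\ge\eta$. For $i<j\le b$, let $w_{ij}$ be $\eta$-spread with respect to $\mu_i\times\mu_j$. Let $I_1,\dots,I_b$ be independent random $t$-tuples, where the law of $I_i$ has moderate density with respect to $\mu_i^t$. Put
$$H=\prod_{i<j}\ \prod_{y\in I_i,\ y'\in I_j}w_{ij}(y,y').\tag{2}$$
If each factor has expectation at least $1-\delta$, then $\mathbb EH\ge1-n^{O(1)}\delta^{1/4}$.

*Proof.* We may assume $\delta$ is smaller than any prescribed absolute power of $1/n$. Give each coordinate its marginal law. With probability at least $1-\delta$, a coordinate of $I_i$ takes a value where this marginal has density at least $\delta$ with respect to $\mu_i$. Restricted to such values, any joint law of coordinates has moderate density with respect to the product of its marginals. Thus, by taking $p$ large, we can make the exceptional tuples in Lemma 5 contribute at most $\delta$, even when weighted by a moderate function.

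Fix $j$ and a coordinate $y$ of an earlier block $I_i$. Put $g(y,I_j)=\prod_{y'\in I_j}w_{ij}(y,y')$. Lemma 5, with $\omega=y$ and the coordinates of $I_j$ as the $u_l$, gives $\mathbb Eg\ge1-\delta_1$ with $\delta_1=O(n^2\sqrt\delta)$. Deleting $t$ edges shows that $g$ is a $\delta_1$-spread kernel in the two variables $y$ and $I_j$.

Let $H_j$ be the product (2) for the first $j$ blocks. Apply Lemma 5 again, now to the kernels $g$, with $\omega=I_j$ and all earlier coordinates as the $u_l$. By edge deletion, excluding a set of values of probability $\beta$ for one coordinate reduces $\mathbb EH_{j-1}$ by at most $2\beta+\mathrm{negl}$. Hence
$$\mathbb EH_j\ge\big(1-O(n^4\sqrt{\delta_1})\big)\big(\mathbb EH_{j-1}-O(n^2\sqrt{\delta_1})\big).$$
Iterate from $H_1=1$. ∎

## 4. Regularisation and blowing up

A *system with $b$ leaves*, where $1\le b\le n$, consists of:

- a product probability measure $\mu=\mu_0\times\dots\times\mu_b$ on $X\times Y^b$;
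- for each pair $e$ of coordinates, a $[0,1]$-valued function $\psi_e$ of those two coordinates.

Its *mass* is $Z=\mathbb E_\mu\prod_e\psi_e>0$, and its *law* is $\pi=\mu\prod_e\psi_e/Z$. There are at most $n^2$ pairs $e$. Let
$$\mathcal R=\{(x,y_1,\dots,y_b):\ c_x(y_i,y_j)\text{ is red for some }i<j\}.$$
A *$(d,\kappa)$-system* has $Z\ge e^{-d}$ and $\pi(\mathcal R)\le e^{-\kappa}$. We will always have $d\le n^7K$ and $K/2\le\kappa\le K$.

**Lemma 7.** Given a $(d,\kappa)$-system, there are a new product measure $\mu$, kernels $w_e$, and numbers $0\le D\le d+1/\eta$ and $n^2/\eta\le Q\le(n/\eta)^{O(1)}$ with the following properties.

1. The density of $\mu$ with respect to the old product measure is at most $\exp(rL^{O(1)})$. The support $\mathcal K$ of $\mu\prod_e w_e$ lies in the support of the old law.
2. Each $w_e$ is $\eta$-spread with respect to $\mu$, is at most $e^L$, and has mean between $1-\eta$ and $1$.
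3. $\sum_e\mathbb E_\mu[w_e\log(1+w_e)]\le D+2n^2$.
4. $\mu(\mathcal K)\le e^{-D+Q}$ and $\mu(\mathcal K\cap\mathcal R)\le e^{-D-\kappa+\Delta}$.

*Proof.* Consider all systems $(\mu,\psi)$ whose law and product measure are supported within the old law and old product measure, respectively. For such a system put
$$D=\mathbb E_\pi\log\frac\pi\mu,\qquad M=\sum_e\mathbb E_\pi\log\frac1{\psi_e},\qquad \Lambda=\log\max\frac{\mu}{\mu_{\rm old}}.$$
These are nonnegative, and $D+M=\log(1/Z)$. Set $\theta=\eta^2/8$ and $r_1=r+L$, and define
$$\Phi=\log\big(\pi(\mathcal R)+e^{-\kappa}\big)+\eta D+\theta M+\frac{\theta}{r_1}\Lambda.$$
Choose a system within $\zeta=\eta^3e^{-r_1}/64$ of the infimum of $\Phi$. The old system has $\Phi\le-\kappa+\log2+\eta d$. So the chosen system satisfies
$$D\le d+1/\eta,\qquad \pi(\mathcal R)\le e^{-\kappa+1+\eta d},\qquad \Lambda\le rL^{O(1)}.\tag{3}$$

Suppose $\pi$ is a convex combination of the laws of other admissible systems. By concavity, the first term of $\Phi$ does not increase on average. So the average change in the sum of the other three terms is at least $-\zeta$. We use this twice.

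*Bounding $M$.* Partition $\pi$ according to the integers $k_e=\lfloor\log(1/\psi_e)\rfloor$. Each part is the law of a system with the same $\mu$: restrict $\psi_e$ to its level set and multiply it by $e^{k_e}$. Each part has $M\le n^2$.

The average increase in $D$ is the entropy of $(k_e)$. A nonnegative integer variable of mean at most $M$ has entropy at most $1+\log(1+M)$. Therefore
$$\theta(M-n^2)\le\eta n^2(1+\log(1+M))+\zeta,$$
which gives $M\le(n/\eta)^{O(1)}$.

*Rectangles.* Let $U$ be a rectangle in two coordinates with $\mu(U)\ge e^{-r_1}$. We claim that $\pi(U)\le(1+\eta)\mu(U)$. We may assume $p:=\pi(U)\ge\mu(U)$.

Put $s=\eta/8$ and split $\pi$ as $s1_U\pi+(1-s1_U)\pi$. Represent the first part by conditioning $\mu$ on $U$. Represent the second by multiplying the relevant $\psi_e$ by $1-s1_U$. The average change in $D$ is
$$-sp\log\frac p{\mu(U)}+p(1-s)\log(1-s)-(1-sp)\log(1-sp)\le-sp\log\frac p{\mu(U)}+s^2p.$$
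The average change in $M$ is $p(1-s)\log\frac1{1-s}\le sp$, and that in $\Lambda$ is at most $spr_1$. Hence
$$\log\frac p{\mu(U)}\le s+\frac{2\theta}\eta+\frac{\zeta}{\eta sp}\le\frac\eta2,$$
which proves the claim.

*The kernels.* Let $\hat w_e$ be the density of the $e$-marginal of $\pi$ with respect to that of $\mu$. Put $M'=2(M+1)/\eta$ and
$$w_e=\hat w_e\cdot1[\hat w_e\le e^L,\ \psi_e\ge e^{-M'}].$$
Since $\mathbb E_\pi(\log\hat w_e)_+\le D+1$, Markov's inequality shows that $w_e$ has mean at least $1-\eta$. Rectangles of measure below $e^{-r_1}$ have $w_e$-mass at most $e^{-r}$. Together with the claim and bilinearity, this proves (2).

By Jensen's inequality and edge deletion,
$$\sum_e\mathbb E_\mu[w_e\log(1+w_e)]\le\mathbb E_\pi\log\prod_e(1+w_e)\le D+\log\mathbb E_\mu\prod_e(1+w_e)\le D+2n^2.$$
On $\mathcal K$ we have $\pi/\mu\ge e^{-n^2M'}/Z\ge e^{D-n^2M'}$. Combining this with the bounds in (3) gives properties 1 and 4. ∎

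Fix the output of Lemma 7. For $x\in X$, define the measure $m_i^x=w_{0i}(x,\cdot)\mu_i$ on $Y$. For $(x,\mathbf y)\in X\times Y^b$, put $W(x,\mathbf y)=\sum_e\log(1+w_e)$. Since $\prod_e w_e\le e^W$, property 4 gives
$$\mathbb E_\mu\Big[1_{\mathcal R}\,1[W\le D+2\Delta]\prod_e w_e\Big]\le e^{-\kappa+3\Delta}.\tag{4}$$

Let $t\in\{2,n\}$. For $T=(I_1,\dots,I_b)\in(Y^t)^b$, define $H(T)$ by formula (2). Each $\tau\in[t]^b$ picks out a *transversal* $T_\tau\in Y^b$. Call $(x,T)$ *tame* if $W(x,T_\tau)\le D+\Delta$ for **every** $\tau$.

**Lemma 8.** For each $x$ and $i$, let $a_i^x$ be a measure on $Y^t$ of moderate density with respect to $\mu_i^t$, all of whose coordinate marginals are at most $m_i^x$. Suppose $\mathbb E_x|a_i^x|\ge1-3\eta$ for each $i$.

Then there is a set $X_0\subseteq X$, on which $\frac12\le|a_i^x|\le|m_i^x|\le2$ for all $i$, such that
$$\lambda(x,T)=1_{X_0}(x)\,\mu_0(x)\,H(T)\prod_i a_i^x(I_i)$$
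gives mass at least $\frac12$ to the tame pairs. Moreover, for all $\tau$ and all moderate $f\ge0$,
$$\int f(x,T_\tau)\,d\lambda\le(1+2n^4\eta)\,\mathbb E_\mu\Big[f\prod_e w_e\Big]+\mathrm{negl}.\tag{5}$$

*Proof.* For (5), delete all edges of $H$ that are not inside $T_\tau$ and use the bound on the marginals. This works for any $X_0$.

*Total mass.* Spreadness shows that $\mathbb E_x(|m_i^x|-1-\eta)_+$ is negligible. Hence
$$1-\sqrt\eta\le|a_i^x|\le|m_i^x|\le1+\sqrt\eta$$
outside a set of $x$ of measure $O(\sqrt\eta)$.

For measures $\alpha,\beta$ of moderate density, the bilinear form
$$q_{ij}(\alpha,\beta)=(1+\eta)|\alpha||\beta|-\int w_{ij}\,d\alpha\,d\beta$$
is at least $-\mathrm{negl}$. It is therefore monotone in each argument, up to a negligible error. Lemma 6 for the triangle $w_{0i}w_{0j}w_{ij}$, together with edge deletion for $\mathbb E_x|m_i^x||m_j^x|$, gives
$$\mathbb E_x\,q_{ij}(m_i^x,m_j^x)\le n^{O(1)}\eta^{1/4}.$$

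Let $X_0$ be the set of $x$ for which the above bounds on masses hold and $q_{ij}(m_i^x,m_j^x)\le\eta^{1/8}$, for all $i<j$. Its measure is at least $1-n^{O(1)}\eta^{1/8}$. By monotonicity, for $x\in X_0$ the normalised measures $a_i^x$ satisfy Lemma 6 with $\delta=O(\eta^{1/8})$. Thus $|\lambda|\ge1-\xi$, where $\xi=n^{O(1)}\eta^{1/32}$. We may assume $\xi\ge 2n^4\eta$.

*Tameness.* Write $W_\tau=W(x,T_\tau)$, let $\overline W$ be the average of the $W_\tau$, and put $W_0=D-2Q$. By (5) and property 4,
$$\lambda(W_\tau<W_0)\le2e^{-Q}+\mathrm{negl}.$$
There are at most $n^n$ transversals. So the set $\Omega_1$ on which all $W_\tau\ge W_0$ has mass at least $1-2\xi$. By (5) and property 3, $\int\overline W\,d\lambda\le(1+\xi)(D+3n^2)$. Hence
$$\int_{\Omega_1}(\overline W-W_0)\,d\lambda=O(\xi D+Q).$$
By Markov's inequality, $\overline W-W_0=O(\xi D+Q)$ on a subset of $\Omega_1$ of mass at least $\frac12$.

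Identify $[t]$ with a quotient of the additive group of the field $\mathbb F_n$, with quotient map $\varphi$. Choose distinct $z_1,\dots,z_b\in\mathbb F_n$. For any $\tau$, consider the $n^2$ transversals
$$\tau+\big(\varphi(uz_i+v)\big)_{i\le b},\qquad u,v\in\mathbb F_n.$$
They include $\tau$, and they are uniformly distributed on every pair of coordinates. Each term of $W_\tau$ depends on at most two coordinates of $\tau$, so the average of $W$ over these transversals is $\overline W$. On $\Omega_1$ it follows that $W_\tau-W_0\le n^2(\overline W-W_0)$.

On the subset found above, every transversal therefore has $W_\tau\le D+O(n^2(\xi D+Q))\le D+\Delta$. The last inequality holds by the choice first of $\eta$ and then of $K$. ∎

We also use the following averaging fact. It is proved by discarding the indices that fail either conclusion.

> **(A)** Suppose $\sum_s p_s\lambda_s$ has mass at least $q>0$ and gives mass at most $\beta$ to a bad set. Suppose $\sum_s p_sc_s\le C$, where $p_s,c_s>0$. Then some $\lambda_s$ has mass at least $qc_s/(4C)$ and bad proportion at most $4\beta/q$.

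The *level* of a value of $w_e$ is $\lfloor\log(1+w_e)\rfloor$. There are at most $L+2$ levels, and $(L+2)^{n^2}\le e^\Delta$.

## 5. Building a system with $n$ leaves

The next lemma uses the dense-or-sparse dichotomy of Erdős and Hajnal [5]; see [2] for a version for triples.

**Lemma 9.** Let $\alpha,\beta$ be probability measures on $X,Y$ with negligible atoms. Let $E\subseteq X\times Y$ have measure $\gamma\ge e^{-2L}$. Then there is a probability law
$$\phi(x,y,y')=\rho(x)\,\nu(y)\,\nu(y')\,g(x,y)\,g'(x,y')\,h(y,y')$$
with the following properties.

- $\rho$ and $\nu$ are probability measures of moderate density with respect to $\alpha$ and $\beta$, and $\rho$ is the $x$-marginal of $\phi$.
- $0\le h\le1$, $g,g'\ge0$, and $\max g\cdot\max g'\le\gamma^{-2}e^{3n^2K}$.
- Almost surely $(x,y),(x,y')\in E$.
- $c_x(y,y')$ is red with probability at most $e^{-K}$.

*Proof.* Let $\deg y=\alpha\{x:(x,y)\in E\}$ and $Y'=\{y:\deg y\ge\gamma/2\}$, so that $\beta(Y')\ge\gamma/2$. For a sequence $A$ of points of $X$, define a measure on $Y'$ by
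$$u_A(y)=\beta(y\mid Y')\prod_{x\in A}\frac{1_E(x,y)}{\deg y}.$$
If the points of $A$ are independent samples from $\alpha$, then $\mathbb E|u_A|=1$.

Take $A=(x_1,\dots,x_n)$. Let $v_A$ be the restriction of $u_A$ to the columns in which $A$ is an $n$-clique of colour $c$. By (R), for one of the two colours $c$ we have $\mathbb E|v_A|\ge p:=4^{-n^2}/4$. Call $A$ *good* if
$$|v_A|\ge\frac p{4n}\max\big(1,|u_{A-x_1}|,\dots,|u_{A-x_n}|\big).$$
The other sequences contribute at most $p/2$ to $\mathbb E|v_A|$, and $|v_A|\le(2/\gamma)^n$. So $A$ is good with probability at least $(p/2)(\gamma/2)^n$.

Fix a good $A$ and put $\bar v=v_A/|v_A|$. Let $G_i$ be the graph of pairs that are red in each of the rows $x_1,\dots,x_i$. There is no $K_n$ in $G_n$ on the support of $\bar v$, since it would form a homogeneous grid with $A$.

Put $\delta=e^{-nK}$ and $\sigma=\delta^n/(2n)$. We claim there are sets $S,S'$ of $\bar v$-measure at least $\sigma$ between which $G_n$ has density less than $\delta$. Otherwise we could embed $K_n$ greedily. At step $j$, each remaining candidate set has measure at least $\delta^{j-1}$. Vertices adjacent to less than a $\delta$-fraction of some later candidate set have total measure at most $n\sigma=\delta^n/2$. So a suitable unused vertex always exists, a contradiction.

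Let $i$ be the first index at which the density of $G_i$ on $S\times S'$ is less than $e^{-K}$ times that of $G_{i-1}$. Then
$$z:=(\bar v\times\bar v)\big(G_{i-1}\cap(S\times S')\big)\ge\sigma^2e^{-nK}.$$

By averaging, we can fix $i$ and all $x_j$ with $j\ne i$ so that the set of $x=x_i$ giving a good sequence with index $i$ has measure at least $(p/2n)(\gamma/2)^n$. Let $\rho$ be $\alpha$ conditioned on this set. Let $\nu$ be the normalisation of $u_{A-x_i}$, and let $h=1_{G_{i-1}}$. Neither $\nu$ nor $h$ depends on $x$. Finally put
$$g(x,\cdot)=1_S\,\bar v/\nu,\qquad g'(x,\cdot)=1_{S'}\,\bar v/(z\nu),$$
where $S,S',\bar v,z$ depend on $x$.

Goodness gives $\bar v/\nu\le8n/(\gamma p)$ and $|u_{A-x_i}|\ge\gamma p/(8n)$. All the stated properties follow. ∎

**Lemma 10.** If there is a $(d,\kappa)$-system with $b\le n/2$ leaves, then there is a $(4d+n^4K,\ \kappa-O(\Delta))$-system with $2b$ leaves.

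*Proof.* Apply Lemma 7. Fix $i$ and let $m_i$ be the measure $w_{0i}\cdot(\mu_0\times\mu_i)$.

Consider each set $E$ with $m_i(E)\ge\eta/(L+2)$ on which $w_{0i}$ has a constant level $\ell$. Its $\mu_0\times\mu_i$-measure is at least $e^{-\ell-n}$. Lemma 9 supplies a law $\phi$ for $E$ with
$$\max g\cdot\max g'\le e^{2\ell+4n^2K}.$$

Take a nonnegative combination $\sum p_\phi\phi$ of these laws and their mirror images, with equal weights on mirror pairs. Choose it to have maximum mass subject to its $(x,y)$-marginal being at most $m_i$. The set where this inequality is strict has $m_i$-measure less than $\eta$. Otherwise its intersection with some level would be one of the sets $E$, and we could add more mass.

Thus $1-2\eta\le\sum p_\phi\le1$. Apply Lemma 8 with $t=2$ and
$$a_i^x=\sum_\phi p_\phi\,\phi(x,\cdot,\cdot)/\mu_0(x).$$

Expand $\lambda=\sum_s p_s\lambda_s$. Here $s$ specifies a law $\phi_i$ for each $i$ and the levels of all factors of $H$, and $p_s=\prod_i p_{\phi_i}$. Keep only those $s$ for which the support of $\lambda_s$ contains a tame pair. The retained mass is at least $\frac12$.

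The index $s$ determines the level of every term of every $W_\tau$. So $W_\tau\le D+2\Delta$ throughout the retained part. Each pair of points from different blocks lies in a transversal. By (4) and (5), the retained mass on which such a pair is red in row $x$ is at most $3\cdot2^be^{-\kappa+3\Delta}$. By deleting all edges of $H$, the mass on which a pair inside a block is red is at most $b2^{b+2}e^{-K}$. The total red mass is therefore at most $e^{-\kappa+O(\Delta)}$.

Put $\rho_s=1_{X_0}\mu_0\prod_i(\rho_{\phi_i}/\mu_0)$. Since $\sum_\phi p_\phi\rho_\phi(x)/\mu_0(x)=|a_i^x|\le2$ on $X_0$, we have
$$\sum_s p_s(1+|\rho_s|)\le e^{2\Delta}.$$
By (A), some retained $s$ has $|\lambda_s|\ge e^{-O(\Delta)}(1+|\rho_s|)$ and red proportion at most $e^{-\kappa+O(\Delta)}$.

The normalisation of $\lambda_s$ is the law of a system with $2b$ leaves. Its product measure consists of $\rho_s/|\rho_s|$ and two copies of each $\nu_{\phi_i}$. Its pair functions are the functions $g,g',h$ and the factors of $H$ restricted to their levels, each divided by its maximum.

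At a tame pair in the support, the sum of the levels of the factors of $H$, plus $\sum_i2\ell_i$, is at most $4\overline W\le4(D+\Delta)$. So the product of the maxima is at most $\exp(4(D+\Delta)+n^2+4bn^2K)$. The new mass is therefore at least $e^{-4d-n^4K}$. The same bound shows that $1/|\rho_s|$ is moderate, so the new measures have moderate densities with respect to the $\mu_i$. ∎

Start with one leaf, uniform measures and $\psi=1$. This is a $(0,K)$-system. After $\log_2n$ applications of Lemma 10 we have an $(n^6K,\ K-O(\Delta\log n))$-system with $n$ leaves.

## 6. Proof of Theorem 2

A system with $n$ leaves *extends* a set $A\subseteq X$ if every $(x,y_1,\dots,y_n)$ in the support of its law satisfies the following:

- $x\notin A$;
- all pairs $y_iy_j$ with $i<j$ are blue in every row of $A$;
- all pairs of $A\cup\{x\}$ are blue in every column $y_i$.

Every system extends the empty set.

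**Lemma 11.** If a $(d,\kappa)$-system extends $A$, then some $(d+O(\Delta),\ \kappa-O(\Delta))$-system extends a set of size $|A|+1$.

*Proof.* Apply Lemma 7.

*Monochromatic blocks.* Put $J=6\cdot4^{n^2}\eta^{-n}$. If $|m_i^x|>2$, set $a_i^x=0$. Otherwise consider symmetric measures on $n$-tuples of distinct points that are monochromatic in row $x$. Let $a_i^x$ be one of maximum mass subject to $a_i^x\le J(m_i^x)^{n}$ and to its marginals being at most $m_i^x$.

The set where the marginal is less than $m_i^x$ has $m_i^x$-measure less than $\eta$. Otherwise, by (R), the monochromatic tuples in that set have $J(m_i^x)^n$-mass at least 3. One of them would be below its cap, and we could add mass. The rows with $|m_i^x|>2$ contribute negligibly to $\mathbb E_x|m_i^x|$, by spreadness. Hence $\mathbb E_x|a_i^x|\ge1-3\eta$, and Lemma 8 applies with $t=n$.

For a vector $\mathbf c$ of $n$ colours, define a measure on $X$ by
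$$\sigma_T(x)=\mu_0(x)\prod_i\prod_{y\in I_i}w_{0i}(x,y)$$
if $x\in X_0$, the pair $(x,T)$ is tame, and each $I_i$ is an $n$-clique of colour $\mathbf c_i$ in row $x$. Set $\sigma_T(x)=0$ otherwise.

Let $T$ have law $\prod_i\mu_i^n$. By Lemma 8, some $\mathbf c$ satisfies
$$\mathbb E_T\,H(T)|\sigma_T|\ge\tfrac12(2J)^{-n}\ge e^{-\Delta}.$$
Edge deletion gives $\mathbb EH\le2$. So by Cauchy–Schwarz,
$$\mathbb E_T\,H(T)|\sigma_T|^2\ge\tfrac12e^{-2\Delta}.\tag{6}$$

*The dichotomy.* Fix $T$. Call distinct $x,x'$ in the support of $\sigma_T$ *useful* if every block contains a column $y$ with $c_y(x,x')$ blue. Label every other pair by a block in all of whose columns it is red. If $n$ rows pairwise had the same label $i$, they would form a homogeneous grid with $I_i$.

By Ramsey's theorem for $n$ colours, any $R=n^{n^2}$ rows in the support therefore contain a useful pair. Sampling $R$ rows shows that useful or equal pairs have $\sigma_T\times\sigma_T$-mass at least $|\sigma_T|^2/R^2$. Equal pairs have negligible mass.

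Combine this with (6), and pigeonhole over the $n^n$ possible positions of the blue columns. Then delete all edges incident with the other points of $T$. We find that the measure
$$\omega(x,x',\mathbf y)=\mu_0(x)\mu_0(x')\prod_i\mu_i(y_i)\,w_{0i}(x,y_i)\,w_{0i}(x',y_i)\prod_{1\le i<j}w_{ij}(y_i,y_j)$$
gives mass at least $e^{-O(\Delta)}$ to the event
$$x\in X_0,\quad x\ne x',\quad c_{y_i}(x,x')\text{ is blue for all }i,\quad W(x,\mathbf y),\,W(x',\mathbf y)\le D+\Delta.\tag{7}$$

Deleting the edges at $x'$ and using (4) gives
$$\omega\big((x,\mathbf y)\in\mathcal R,\ W(x,\mathbf y)\le D+2\Delta\big)\le3e^{-\kappa+3\Delta},\tag{8}$$
and the same holds with $x'$ in place of $x$. Since $\kappa\ge K/2=n^2\Delta/2$, we may add the condition $(x,\mathbf y)\notin\mathcal R$ to (7) and still retain mass $e^{-O(\Delta)}$.

*The new system.* Restrict $\omega$ to the event that $x\in X_0$, $x'\ne x$, all $c_{y_i}(x,x')$ are blue, and all $c_x(y_i,y_j)$ are blue. Split this measure according to $x$ and the levels of the terms of $W(x',\mathbf y)$. Keep the classes whose levels sum to at most $D+\Delta$.

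The retained mass is at least $e^{-O(\Delta)}$. By (8), the part with $(x',\mathbf y)\in\mathcal R$ has mass at most $3e^{-\kappa+3\Delta}$. Apply (A) with $p_s=\mu_0(x)$ and $c_s=1$. We obtain a fixed $x$ and fixed levels for which the measure on $(x',\mathbf y)$ has mass at least $e^{-O(\Delta)}$ and red proportion at most $e^{-\kappa+O(\Delta)}$.

With $x$ fixed, every condition imposed involves at most two of the coordinates $x',y_1,\dots,y_n$. So this measure, normalised, is the law of a system with product measure
$$\mu_0\times\prod_i m_i^x/|m_i^x|.$$
Dividing the pair functions by their maxima costs a factor of at most $e^{D+\Delta+n^2}$. Normalising the $m_i^x$ costs at most $2^n$. Thus the new mass is at least $e^{-d-O(\Delta)}$.

On the support of the new law, both $(x,\mathbf y)$ and $(x',\mathbf y)$ lie in $\mathcal K$, and hence in the support of the old law. Together with the conditions imposed, this shows that the new system extends $A\cup\{x\}$. ∎

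Apply Lemma 11 $n$ times to the system from Section 5. The total change in each parameter is $O(n\Delta)=O(K/n)$. So $d\le n^7K$ and $\kappa\ge K/2$ throughout, as required.

The final system extends an $n$-set $A$. Its law is at most $e^d\mu$, so the probability that two of the $y_i$ coincide is negligible. Any tuple in its support with distinct $y_i$ gives an all-blue grid $A\times\{y_1,\dots,y_n\}$. This contradicts our assumption. Hence $G(n)\le\lceil\exp(r^3)\rceil=2^{n^{O(1)}}$. ∎

## 7. Proof of Proposition 1

Describe an increasing tuple by its sequence of consecutive $\delta$-values, and call the $m$ binary digits *heights*. Join heights $a>b$ in a graph $\Gamma$ if $(c,b,a)$ is an edge for some $c<b$. The powers of two indexed by an independent set of $\Gamma$ are independent in the 4-graph. So $\Gamma$ has no independent $n$-set.

If $ab\in\Gamma$ with $a>b$, then no $(b,a,d)$ with $d<a$ is an edge. Otherwise five vertices with sequence $(c,b,a,d)$ would span four edges.

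For each height $a$, define four graphs on the heights below $a$. They join $b>c$ when, respectively, $(c,b,a)$, $(b,c,a)$, $(a,b,c)$ or $(a,c,b)$ is an edge. All four are triangle-free. Indeed, a triangle $b>c>d$ in the first or second graph gives four edges on five vertices with sequence $(d,c,b,a)$ or $(b,c,d,a)$. The other two cases are mirror images.

Let $h=\lceil\log_2n\rceil$ and suppose $m\ge(32hn)^{5h+1}$. We build a clique $S$ of $\Gamma$, together with a set $U$ of common $\Gamma$-neighbours lying below $S$. We maintain that no graph belonging to an element of $S$ has an edge inside $S$ or between $S$ and $U$. Start with $S$ empty and $U$ the set of all heights, and repeat the following step.

- Suppose that in one of these graphs some vertex of $U$ has at least $|U|/(32hn)$ neighbours in $U$. Replace $U$ by that neighbourhood. This graph is then empty on $U$ from now on.
- Otherwise, Turán's theorem gives $b\in U$ with at least $|U|/(4n)$ lower $\Gamma$-neighbours in $U$. Add $b$ to $S$. Keep those lower neighbours that are joined to $b$ in none of the at most $4h$ graphs. At least $|U|/(8n)$ remain.

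After at most $5h$ steps we have $|S|=h$. Consider the $2^h\ge n$ integers whose nonzero digits lie in $S$. The sequence of any four of them either has its largest entry in the middle or is of one of the four types above. In neither case is it an edge. So these integers form an independent set, a contradiction. Therefore $m\le n^{O(\log n)}$. ∎
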